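\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}\newcommand{\Z}{\mathbb Z}
\newcommand{\tr}{\operatorname{tr}}\newcommand{\im}{\operatorname{Im}}
\newcommand{\Var}{\operatorname{Var}}\newcommand{\mes}{\operatorname{mes}}

\begin{document}
\title[The skew-shift at small coupling]{Positive Lyapunov exponent at all energies and localization for the skew-shift at small coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the Schr\"odinger operator on $\Z$ with potential $2\lambda\cos2\pi(x+ny+\binom n2\alpha)$. For every $0<\lambda<1$ we find a positive measure set of frequencies, given by conditions on the continued fraction, for which the Lyapunov exponent is bounded away from zero at all energies. For these frequencies the transport exponents vanish at every phase. For almost all of them there is Anderson localization on the whole spectrum for almost every phase.
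\end{abstract}

\section{Introduction}
Han and Jitomirskaya \cite{HJ} showed that, for a wide class of zero entropy systems, a positive and continuous Lyapunov exponent forces the transport exponents to vanish. One of their main examples is the skew-shift $f(x,y)=(x+y,y+\alpha)$ of $\T^2$. For this map their hypothesis is itself a central open problem. Let $\phi(x)=2\lambda\cos2\pi x$, $\theta=(x,y)$, and
\[
H_\theta u(n)=u(n+1)+u(n-1)+\phi\big(x+ny+\tbinom n2\alpha\big)u(n).
\]
Herman's bound $L(E)\ge\log\lambda$ \cite{He} gives a positive Lyapunov exponent for $\lambda>1$. For the almost Mathieu operator this threshold is sharp. For the skew-shift it is conjectured that $L(E)>0$ for all $\lambda>0$ and all $E$, and that localization holds at every coupling; see \cite{GF}, \cite[Chapter 15]{B3}, \cite{HLS2}.

Localization at large coupling is due to Bourgain, Goldstein and Schlag \cite{BGS}. At small coupling the closest results are Bourgain's: positivity at most energies for small $\alpha$ \cite{B1}, and existence of some point spectrum for a positive measure set of $\alpha$ \cite{B2}. Finite-size criteria and perturbative evidence are given in \cite{HLS1,HLS2}. Kr\"uger \cite{Kr} treated one energy for a modified potential. Localization at all couplings was recently proved for the tangent \cite{SW} and for monotone sampling functions \cite{JSY}, by methods that do not cover the cosine.

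Here we prove both conjectured statements, with no exceptional energies, for every $0<\lambda<1$ and a positive measure set of frequencies.

\begin{thm}\label{main}
Let $0<\lambda<1$. For infinitely many primes $\ell$ there are $\gamma>0$ and $J\ge4$ with the following property. Let $\mathcal A$ be the set of irrational $\alpha=[0;a_1,a_2,\dots]$ with
\[
a_1=\tfrac{\ell-1}2,\quad a_2=2,\quad a_3\ge J,\quad a_4=\dots=a_J=1,\quad a_{J+j}\le j^2\ \ (j\ge1).
\]
For every $\alpha\in\mathcal A$, the function $L$ is continuous and $L(E)\ge\gamma$ for all $E\in\R$.
\end{thm}

The set $\mathcal A$ has positive measure, consists of Diophantine numbers, and contains quadratic irrationals.

\begin{thm}\label{loc}
For every $\theta\in\T^2$ and almost every $\alpha\in\mathcal A$, the operator $H_\theta$ has pure point spectrum with exponentially decaying eigenfunctions.
\end{thm}

Theorem \ref{main} verifies the hypotheses of \cite[Theorem 1.6]{HJ}, which gives the following.

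\begin{cor}
For every $\alpha\in\mathcal A$, $\theta\in\T^2$ and $p>0$,
\[
\beta^+_\theta(p):=\limsup_{t\to\infty}\frac{\log\sum_n(1+|n|)^p|\langle e^{-itH_\theta}\delta_0,\delta_n\rangle|^2}{p\log t}=0.
\]
\end{cor}

\begin{rem}
We do not prove the conjecture for all irrational $\alpha$. The set $\mathcal A$ depends on $\lambda$, the numbers $\ell,J,\gamma$ come from compactness arguments, and $\lambda=1$ is not treated.
\end{rem}

As in \cite{B1}, we view a skew-shift with nearly rational frequency as a quasiperiodic system whose frequency drifts slowly. The difficulty is that growth gained over one stretch can be undone over a later one. We first show that at $\alpha=2/\ell$ every interior energy is crossed by a whole band of some periodic family. This uses a stationary phase estimate for rotation numbers, and an $\ell$-adic argument to keep the gaps open. The crossing produces corners of the complexified Lyapunov exponent near the real axis. We then rescale the transfer matrices to a path in a tree and show that the path cannot be retraced through such a corner.

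Section 2 collects background. Section 3 states six key lemmas and deduces Theorem \ref{main}. The lemmas are proved in Sections 4--8, and Theorem \ref{loc} in the Appendix.

\section{Preparation}
We fix $0<\lambda<1$ and write $e(x)=e^{2\pi ix}$, $s_*=\frac1{2\pi}\log\frac1\lambda$.

\subsection{Cocycles and Lyapunov exponent}
Until the Appendix we translate $y$ by $\alpha/2$, so that the phase at site $j$ is $x_j=x+jy+j^2\alpha/2$. For an interval $I$, let $A_I(x,y)$ be the ordered product of the matrices
\[
\begin{pmatrix}E-\phi(x_j)&-1\\1&0\end{pmatrix},\qquad j\in I\cap\Z.
\]
Put $A_n=A_{[0,n)}$, $u_n=\frac1n\log\|A_n\|$, $L_n=\int_{\T^2}u_n$ and $L=\lim L_n=\inf L_n$. We write $\max u_n$ for the maximum over real $x,y$. The entries of $A_n$ are trigonometric polynomials, so
\begin{equation}\label{PL}
u_n(x+is,y+it)\le\max u_n+2\pi(|s|+n|t|).
\end{equation}
The mean $\int u_n(x+is,y)\,dx$ is convex and $2\pi$-Lipschitz in $s$. For real $y$, Herman's argument gives
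\begin{equation}\label{Her}
\int_\T u_n(x+is,y)\,dx\ge2\pi(|s|-s_*).
\end{equation}

\subsection{Rational frequencies}\label{rat}
Let $\alpha=2/\ell$, $\ell\ge1$. For real $c$, the matrix $A_\ell(\cdot+is,c)$ is a cocycle over the rotation by $\ell c$. Put
\[
\Lambda(c,s)=\Lambda_\ell(c,s)=\lim_n\int_\T u_n(x+is,c)\,dx .
\]
This is $1$-periodic in $c$, and even, convex and $2\pi$-Lipschitz in $s$. Call $(c,s)$ \emph{hyperbolic} if the cocycle is uniformly hyperbolic. For rational $c$ this means that the trace over a period avoids $[-2,2]$ on the line $\im x=s$. We use these facts from \cite{Av}.
\begin{itemize}
\item The hyperbolic set is open. On it $\Lambda$ is smooth and $\partial_s\Lambda$ is locally constant.
\item For irrational $c$, $\Lambda(c,\cdot)$ is piecewise affine with slopes in $\frac{2\pi}\ell\Z$. If $\Lambda(c,s)>0$, then $(c,s)$ is hyperbolic exactly when $s$ is not a corner.
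\end{itemize}
The case $\ell=1$ is the almost Mathieu cocycle, for which
\begin{equation}\label{AMO}
\Lambda_1(c,s)=\max\{\Lambda_1(c,0),\,2\pi(|s|-s_*)\},\qquad c\notin\Q .
\end{equation}

We also use two standard facts about slowly varying products. Fix $(c,s)$ with $c$ irrational, and $\epsilon>0$. Take $n_1$ large and divisible by $\ell$. Consider a sufficiently long product $P$ of $n$ transfer matrices in which each successive block of length $n_1$ is sufficiently close, factor by factor, to $A_{n_1}(x+is,c)$ at its own initial phase $x$.
\begin{itemize}
\item[(S1)] We have $\frac1n\log\|P\|\le\Lambda(c,s)+\epsilon$, by the uniform upper bound of \cite{Fu}.
\item[(S2)] If $(c,s)$ is hyperbolic, invariant cones give $\frac1n\log\|P\|\ge\Lambda(c,s)-\epsilon$. They also show that $\log\|P\|$ is additive under concatenation up to a bounded error. This additivity holds for rational $c$ as well.
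\end{itemize}

\subsection{Three quoted results}
\begin{lemma}[Avalanche principle \cite{GS,DK}]\label{AP}
Let $B_1,\dots,B_m\in SL(2,\C)$ and let $\mu$ be large. If $\|B_j\|\ge\mu$ and $\|B_{j+1}B_j\|\ge\mu^{-1/2}\|B_{j+1}\|\|B_j\|$ for all $j$, then
\[
\Big|\log\|B_m\cdots B_1\|+\sum_{j=2}^{m-1}\log\|B_j\|-\sum_{j=1}^{m-1}\log\|B_{j+1}B_j\|\Big|\le Cm/\mu.
\]
\end{lemma}

\begin{lemma}[{\cite[Theorem 1.1]{APR}}]\label{APR}
Let $v$ be locally integrable on a plane domain, with $\Delta v$ a locally finite signed measure. The absolutely continuous part of $\Delta v$ vanishes almost everywhere on $\{v=0\}$.
\end{lemma}

\begin{lemma}[\cite{FJK}]\label{FJK}
If $|\vartheta-p/q|\le q^{-2}$ with $(p,q)=1$, then $|\sum_{0\le j<N}e(\vartheta j^2+\vartheta'j)|\le C(Nq^{-1/2}+q^{1/2})$ for all real $\vartheta'$.
\end{lemma}

\section{Key lemmas and proof of Theorem \ref{main}}
\subsection{The frequency $2/\ell$}
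Let $\alpha=2/\ell$. For rational $y$ with denominator $b$, put $D_y(x)=\tr A_{b\ell}(x,y)$.

\begin{lemma}\label{fluct}
Let $|E_0|<2+2\lambda$. The following holds for $y=0$ and for infinitely many other $y\in\Q/\Z$. There are $k\ge1$ and a neighborhood of $E_0$ such that, for $E$ in this neighborhood and all large $\ell\equiv1\pmod{4k}$, we have $\max_\R D_y\ge2$ and $\min_\R D_y\le-2$.
\end{lemma}

\begin{lemma}\label{simple}
The following holds for all but finitely many $y\in\Q/\Z$. For every large prime $\ell$ and every $E$, at least one of $D_0^2-4$ and $D_y^2-4$ has only simple zeros.
\end{lemma}

For fixed $\ell$ and $E$ we make three definitions.
\begin{itemize}
\item A rational $y$ is \emph{transversal} if, for some $n$ with $\ell\mid n$ and $ny\in\Z$, the function $D=\tr A_n(\cdot,y)$ takes both values $\pm2$ on $\R$ and the real zeros of $D^2-4$ are simple.
\item A compact interval is \emph{admissible} if there is one $s\ge0$ such that $(c,s)$ is hyperbolic and $\Lambda(c,s)>2\pi s$ for all its points $c$. Single points are allowed. An admissible point lies in the interior of an admissible interval, and $\Lambda(c,\cdot)>0$ there.
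\item An \emph{anchor} is an admissible point which is a limit of irrationals $c_n$ such that $\Lambda(c_n,\cdot)$ has a corner at some $s_n\to0$.
\end{itemize}

\begin{lemma}\label{anch}
Every transversal $y_0$ is a limit of transversal anchors different from $y_0$.
\end{lemma}

\begin{lemma}\label{edge}
There is $\epsilon_0>0$ such that, for large $\ell$ and $|E|\ge2+2\lambda-\epsilon_0$, every point is admissible.
\end{lemma}

\subsection{Nearby frequencies}
\begin{lemma}\label{growth}
Fix $\ell$ and $E_0$. Suppose that {\rm(a)} some admissible interval contains two anchors, or {\rm(b)} every point is admissible. Then there is $\gamma>0$ with the following property. For each $T\ge1$, if $\delta=\alpha-2/\ell>0$ and $|E-E_0|$ are small enough, then $\max u_n\ge\gamma$ for all $n\le T/\delta$.
\end{lemma}

\begin{lemma}\label{crit}
For each $\gamma>0$ there is $R$ with the following property. Let $|E|\le5$ and $n_0\ge1$. Suppose that $\max u_n\ge\gamma$ for all $n\le Rn_0$, and that
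\begin{equation}\label{DC}
\|k\alpha\|_\T\ge\frac1{n\,\omega(n)}\quad(1\le k\le n,\ n\ge n_0),\qquad
\omega(n)=4\max\Big\{1,\frac n{Rn_0}\Big\}^{10^{-4}}.
\end{equation}
Then $L\ge\gamma/2$. Moreover, for an absolute $\beta>0$ and all $N\ge N^*(\gamma,n_0)$,
\begin{equation}\label{LDT}
\max u_N\le L+N^{-\beta},\qquad\mes\{u_N<L-N^{-\beta}\}\le e^{-N^\beta}.
\end{equation}
\end{lemma}

\subsection*{Proof of Theorem \ref{main}}
For each $|E_0|\le2+2\lambda-\epsilon_0$ choose $y\ne0$ satisfying both Lemma \ref{fluct} and Lemma \ref{simple}. Take a neighborhood of $E_0$ on which Lemma \ref{fluct} holds for both $0$ and $y$, and pass to a finite cover. Let $\ell$ be a large prime congruent to $1$ modulo all the integers $4k$ that occur. Dirichlet's theorem provides infinitely many.

At every energy of this interval there is now a transversal rational. Lemma \ref{anch} gives a transversal anchor. Applied again, it gives a second anchor arbitrarily close to the first, so (a) holds. At all other energies (b) holds by Lemma \ref{edge}.

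For each $E_0\in[-4,4]$ take $\gamma$ from Lemma \ref{growth}, then $R$ from Lemma \ref{crit}, and then the neighborhood of $E_0$ that Lemma \ref{growth} gives for $T=R$. Pass again to a finite cover.

Let $\alpha\in\mathcal A$ have convergents $p_i/q_i$. Then $p_2/q_2=2/\ell$ and $0<\delta<1/q_3\le1/J$. Put $n_0=q_3$, so that $Rn_0\le R/\delta$. For $q_i\le n<q_{i+1}$ and $1\le k\le n$ we have $\|k\alpha\|_\T\ge1/(4a_{i+1}n)$. Since $q_i/q_3$ grows at least exponentially, \eqref{DC} holds for each of the finitely many $R$ once $J$ is large. Lemma \ref{crit} now bounds $L$ from below near $[-4,4]$. By \eqref{LDT}, $L_N\to L$ uniformly there, so $L$ is continuous. For $|E|\ge4$ the cocycle is uniformly hyperbolic and $L\ge\log(3-2\lambda)$. \qed

\section{Fluctuations of the rotation number. Proof of Lemma \ref{fluct}}
Lift the action of the one-step matrices on directions to $\R$, continuously in the value of the potential. Let $\rho_I(x,y)$ be the displacement of the resulting lift of $A_I$, averaged over the initial angle. Then $|\rho_I|\le C|I|$, and $\rho_{I\cup I'}=\rho_I+\rho_{I'}+O(1)$ for adjacent intervals. For rational $c$, let $\varrho_c(x)$ be the rotation per site for the periodic potential $\phi(x+nc)$ at energy $E_0$.

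\subsection{Variation in $y$}
\begin{lemma}\label{var}
On an interval of length $r$ we have $\Var_y\rho_{[0,n)}\le Cn(1+nr)$. If $n\to\infty$, $n\alpha\to0$ and $E\to E_0$, then $\int_\T\Var_{y\in\T}\rho_{[0,n)}\,dx=o(n^2)$.
\end{lemma}
\begin{proof}
Let $U(x,y)$ be the average of $\log|w^TA_nv|$ over real unit vectors $v,w$. It is subharmonic in $y$ and equals $\log\|A_n\|+O(1)$. The variation of the angle of $A_nv$ is $\pi$ times the average over $w$ of the number of real zeros of $w^TA_nv$. So the variation of $\rho$ is at most $\pi$ times the Riesz mass of $U$ on the interval. Jensen's formula on discs of radius $C/n$ gives the first claim. On a strip it gives
\[
\int\Var_{y\in\T}\rho_{[0,n)}\,dx\le Cn^2\iint\big(u_n(x,y+is_*/n)-u_n(x,y)\big)\,dx\,dy+Cn.
\]
Fix an irrational $y$. By (S1) and \eqref{AMO}, the first term has upper limit at most $\Lambda_1(y,0)$. The second has lower limit at least $\Lambda_1(y,0)$: either this number is zero, or $(y,0)$ is hyperbolic and (S2) applies. Fatou's lemma finishes the proof.
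\end{proof}

\subsection{Stationary phase}
Fix $y=a/k$, not necessarily in lowest terms, and put $\hat\rho_I=\int\rho_I(x,y)e(-kx)\,dx$. We claim that, as $E\to E_0$ and $\ell\to\infty$ with $\ell\equiv1\pmod{4k}$,
\begin{equation}\label{SP}
\frac{\hat\rho_{[0,k\ell)}}{\sqrt\ell}\to e(\tfrac18)\sqrt{\tfrac k2}\;G(a),\qquad
G(a)=\sum_{j\bmod2k}e\Big(-\frac{j^2}{4k}\Big)h(a+j),
\end{equation}
where $h(j)=\int\varrho_{j/k}(x)e(-kx)\,dx$.

Put $g_n(y')=\int\rho_{[0,n)}(x,y')e(-kx)\,dx$. Since $ky\in\Z$, we have $\hat\rho_{[m,m+n)}=e(km^2/\ell)g_n(y+2m/\ell)$. Cut $I$ into blocks of length $n$ and average over the $n$ offsets. This gives
\begin{equation}\label{blocks}
\hat\rho_I=\frac1n\sum_{m:[m,m+n)\subset I}e(km^2/\ell)\,g_n(y+2m/\ell)+O\Big(1+\frac{|I|}n+\max_{I'}|\hat\rho_{I'}|\Big),
\end{equation}
where $I'$ runs over subintervals of $I$ of length at most $n$.

The stationary points of the exponential are $m_j=j\ell/2k$. Suppose $I$ lies at distance at least $d$ from all of them. By the Kusmin--Landau inequality the partial sums of the exponential are $O(\ell/d)$. By Abel summation the main term of \eqref{blocks} is at most $C\ell(n+\Var g_n)/(dn)$, the variation being taken over the interval traversed. If $|I|\le d$, take $n=\lceil|I|^{1/2}\rceil$. Lemma \ref{var} then gives
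\begin{equation}\label{crude}
|\hat\rho_I|\le C(|I|^{1/2}+\ell/d).
\end{equation}
We split the period according to the distance $d$ to the stationary points.

\emph{The range $d\ge\epsilon\ell$.} Use \eqref{blocks} with $n=\lceil R\sqrt\ell\rceil$, and \eqref{crude} for the end pieces. By the second part of Lemma \ref{var}, the contribution is at most $C\sqrt\ell/R+o(\sqrt\ell)$.

\emph{The range $R\sqrt\ell\le d\le\epsilon\ell$.} Summing \eqref{crude} over dyadic pieces gives at most $C(\sqrt\epsilon+1/R)\sqrt\ell$.

\emph{The range $|m-m_j|\le R\sqrt\ell$.} Use \eqref{blocks} with a large fixed $n$. Here $g_n/n=h(a+j)+O(1/n)+o(1)$, and
\[
e(km^2/\ell)=e(-j^2/4k)\,e(k(m-m_j)^2/\ell).
\]
So the contribution divided by $\sqrt\ell$ tends to $e(-j^2/4k)h(a+j)\int_{-R}^Re(kv^2)\,dv$.

Letting $R\to\infty$ and $\epsilon\to0$ proves \eqref{SP}.

\subsection{Nonvanishing}
Replacing $x$ by $-x$ reflects the potential $\phi(x+nc)$. So $\varrho_c$ is even and $h$ is real. The function $\varrho_0$ is monotone and nonconstant on $[0,\frac12]$. Hence for $k=1$ we have $G(0)=(1-i)h(0)\ne0$.

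Suppose there were an integer $B$ such that, for all $k$, $G(a)=0$ unless $Ba/k\in\Z$. The function $e(a^2/4k)G(a)$ is the Fourier transform modulo $2k$ of $e(-j^2/4k)h(j)$. The latter would be $2B$-periodic, so $h(2B)=e(B^2/k)h(0)$. As $h$ is real, $h(0)=0$ for all $k>2B^2$. Then $\varrho_0$ would be a trigonometric polynomial. But $2\cos\varrho_0=E_0-\phi$ on an interval, and this would extend to $\C$, which growth at infinity forbids.

Thus $G(a)\ne0$ for infinitely many $y=a/k$ modulo $1$. For these $y$ and for $y=0$, \eqref{SP} shows that the lifted rotation number of $A_{b\ell}(x,y)$ has oscillation in $x$ tending to infinity. Being continuous, it passes through two consecutive multiples of $\pi$. At one of these $D_y\ge2$, and at the other $D_y\le-2$. \qed

\section{Slow rotations. Proof of Lemma \ref{anch}}
That the crossing of a whole band leads to a positive exponent in the adiabatic limit was shown, for differential operators, by Fedotov and Klopp \cite{FK}. We need only the leading WKB term.

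\subsection{Passage through a band}
Let $B(x,h)\in SL(2,\R)$ be real analytic and $1$-periodic in $x$. Put $D=\tr B(\cdot,0)$, and assume that the real zeros of $D^2-4$ are simple. Let $X$ be a bounded component of $\{|D|<2\}$. Let $c<c'$ lie in the two adjacent components of $\{|D|>2\}$. Put
\[
\vartheta=\arccos(D/2),\qquad\varepsilon=\frac1\pi\int_Xd\vartheta\in\{0,\pm1\},\qquad S=\frac1\pi\int_Xx\,d\vartheta.
\]
Integration by parts shows that $0<|S|<1$ if $\varepsilon=0$, and that $\varepsilon S\in X$ otherwise.

\begin{lemma}\label{WKB}
As $h\downarrow0$, locally uniformly in $w\in\C$,
\[
\prod_{c\le jh<c'}B((w+j)h,h)=\Gamma_h(w)\big[\cos\pi(\varepsilon w-S/h+\varphi)\,\Pi+o(1)\big].
\]
Here $\varphi$ is a real constant, and $\Gamma_h$ is holomorphic with $\log|\Gamma_h|\asymp1/h$. The constant matrix $\Pi$ has rank one. Its kernel is the contracting line of $B(c,0)$ and its image is the expanding line of $B(c',0)$.
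\end{lemma}
\begin{proof}
At an endpoint $x_0$ of $X$, $B(x_0,0)$ is a nontrivial Jordan block, since $D'(x_0)\ne0$. Let $d$ be the distance to $\partial X$. Near $x_0$ the eigenvalues $\mu^{\pm1}$ of $B(x,0)$ satisfy $\mu=\pm e^\nu$, where $\nu^2$ has a simple zero. An eigenframe of constant determinant is
\[
P=P_0(x)\,\mathrm{diag}(\nu^{-1/2},\nu^{1/2})\begin{pmatrix}1&1\\1&-1\end{pmatrix},
\]
with $P_0$ analytic and invertible. Continue it along the arcs. For $d\gg h$,
\[
P(x+h)^{-1}B(x,h)P(x)=\mathrm{diag}(\mu,\mu^{-1})\big(1+hW+O(h^2d^{-2})\big).
\]
The diagonal of $W$ is $O(d^{-1/2})$, hence integrable, and its other entries are $O(d^{-1})$. A further change of frame $1+hY$, with $Y=O(d^{-3/2})$, removes the latter and leaves an error $O(h^2d^{-5/2})$. These errors sum to $O(R^{-3/2})$ over $d\ge Rh^{2/3}$. So in this zone the product is diagonal up to a relative error $O(R^{-3/2})$.

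For $x=x_0+h^{2/3}v$ with $|v|\le R$, use the frame $P_0\,\mathrm{diag}(h^{-1/6},h^{1/6})$. Each factor becomes
\[
\pm\Big(1+h^{1/3}\begin{pmatrix}0&1\\ \kappa v&0\end{pmatrix}+O(h^{2/3})\Big),\qquad\kappa\ne0.
\]
The product converges, up to sign, to the propagator of Airy's equation.

Let $h\to0$ and then $R\to\infty$. The dominant solution arriving from $c$ becomes the function $\mathrm{Ai}$. On the oscillatory side $\mathrm{Ai}$ contains both exponentials, with coefficients of equal nonzero modulus. The same holds at the other endpoint for the solution that decays towards $c'$. The Wronskian of these two solutions is the coefficient of the dominant term at $c'$. Take for $\Gamma_h$ the product of the large eigenvalues outside $X$, up to sign. The remaining factor is $\cos(\sum_j\vartheta+\text{const})\Pi+o(1)$, and the constant is real because $B$ is real. Finally, comparing the sum with an integral and integrating by parts gives $\sum_j\vartheta=\pi\varepsilon(w-\frac12)-\pi S/h+o(1)$ modulo $\pi$.
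\end{proof}

\subsection*{Proof of Lemma \ref{anch}}
Let $n$ be a period for which $y_0$ is transversal. Then $B(x,h)=A_n(x,y_0+h/n)$ is a cocycle over $x\mapsto x+h$. Let $\varepsilon_i,S_i,\varphi_i$ belong to the components of $\{|D|<2\}$ in one period. Some $\varepsilon_i$ is nonzero, since $D$ takes both values $\pm2$. The numbers $\varepsilon_iS_i$ with $\varepsilon_i\ne0$ are distinct modulo $1$.

Choose a large integer $a$ such that all $a(\frac12-\varphi_i)$ are very close to integers, and put
\[
F(w)=\prod_i\prod_{j=0}^{a-1}\cos\pi\Big(\varepsilon_iw-\frac{S_i+\varepsilon_ij}a+\varphi_i\Big).
\]
Since $a$ is large, the factors with $\varepsilon_i=0$ are nonzero constants. Each other index $i$ contributes simple zeros at $aw\equiv\varepsilon_iS_i+\varepsilon_ia(\frac12-\varphi_i)\pmod1$, and these sets are disjoint. So $F$ has zeros, and all of them are real and simple.

Let $M\to\infty$ through integers with $MS_i\to0\pmod2$ for all $i$. Put $N=aM+1$, $h=a/N$ and $y_1=y_0+h/n$. The trace $\widetilde D=\tr A_{nN}(\cdot,y_1)$ is $1/N$-periodic. Since $1/h=M+1/a$, Lemma \ref{WKB} gives
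\[
\widetilde D(hw)=\Gamma(w)(F(w)+o(1)),\qquad\log|\Gamma|\asymp N.
\]
Hence for large $M$ the function $\widetilde D$ takes both values $\pm2$ on $\R$, and $\widetilde D'\ne0$ at every real point where $|\widetilde D|\le2$. So $y_1$ is transversal. On the line $\im w=1$ we have $\log|\widetilde D|\asymp N$. So $(y_1,h)$ is hyperbolic with $\Lambda(y_1,h)$ bounded below, and $y_1$ is admissible.

The condition on $\widetilde D'$ also shows that $\widetilde D$ avoids $[-2,2]$ on $\im x=\pm s$ for all small $s>0$. The slopes of $\Lambda(y_1,\cdot)$ at $\pm s$ are proportional to the winding numbers of $\widetilde D$ on these lines. They differ, because $\widetilde D$ has real zeros. They still differ for irrational $c$ near $y_1$, so $\Lambda(c,\cdot)$ has a corner in $(-s,s)$. Thus $y_1$ is an anchor. \qed

\subsection{Four almost Mathieu energies}
\begin{lemma}\label{four}
Let $\ell=1$. For each $E\in\{\pm2\pm2\lambda\}$ there is an open interval of $c$ for which $(c,0)$ is hyperbolic.
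\end{lemma}
\begin{proof}
By symmetry we may take $E>0$, and by openness one value of $c$ suffices. For $E=2+2\lambda$ take $c=\frac12$.

For $E=2-2\lambda$, the trace $E-\phi$ lies in $(-2,2]$ and equals $2$ only at $x=\frac12$, with a nondegenerate maximum. Repeat the proof of Lemma \ref{WKB} with $h=1/N$. Now $|\nu|\asymp d$, the diagonal of $W$ is bounded, and the errors $O(h^2d^{-3})$ sum to $O(R^{-2})$ over $d\ge R\sqrt h$. The inner equation is $\psi''+v^2\psi=0$ after scaling. Its even and odd solutions are $\sqrt vJ_{\mp1/4}(v^2/2)$, whose asymptotic phases differ by $\pi/4$. So the connection matrix has diagonal entries of modulus $1/\sin\frac\pi4$. Uniformly in $x$,
\[
\tr A_N(x,1/N)=2\sqrt2\cos(N\Theta+\text{const})+o(1),\qquad\Theta=\int_\T\arccos\frac{E-\phi}2\,dx.
\]
The number $\Theta$ increases from $0$ to $\pi/2$ as $\lambda$ goes from $0$ to $1$. Infinitely often the argument of the cosine is within $\Theta/2<\pi/4$ of $\pi\Z$. For large such $N$ the trace exceeds $2$ in modulus.
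\end{proof}

\section{Reduction modulo $\ell$. Proof of Lemma \ref{simple}}
Let $y$ have denominator $b$. Put $z=e(x)$, $\partial=z\,d/dz$, $\chi=e(y)$, $\zeta=e(1/\ell)$, $\varpi=\zeta-1$, and
\[
W(z)=E-\lambda(z+z^{-1}),\qquad w_n=W(\chi^n\zeta^{n^2}z).
\]
If $\zeta$ is replaced by $1$, the trace over $b$ sites is given by Chambers' formula
\[
w(z)=\Delta_y(E)-\lambda^b(z^b+z^{-b}),\qquad\Delta_y\in\Z[\lambda,\chi][E],\quad\Delta_0(E)=E.
\]

\subsection{Choice of $y$ and of an absolute value}
We claim that for all but finitely many $y$ the sixteen numbers
\begin{equation}\label{units}
\Delta_y(\pm2\pm2\lambda)\pm2\pm2\lambda^b
\end{equation}
are nonzero. The intersection of $\Q(\lambda)$ with the union of the cyclotomic fields lies in some $\Q(e(1/M))$. If one of the numbers vanishes at $y$, then by Galois conjugation it vanishes at $jy$ for every $j\equiv1\pmod M$ prime to $b$. At all these points $|w|\le2$ somewhere on $|z|=1$. These points become dense in $\T$ as $b\to\infty$, so Lemma \ref{four} bounds $b$.

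Fix $y$ with $b\ge5$ for which the numbers \eqref{units} are nonzero. They lie in $\overline\Q[\lambda]$. For every large prime $\ell$, the $\ell$-adic absolute value therefore extends to $\C$ in such a way that they and $\lambda$ are units. (If $\lambda$ is transcendental, start from the Gauss norm.) \emph{In the rest of this section $|\cdot|$ is this absolute value.} We write $X\equiv Y$ for $|X-Y|<1$. Recall that $|\varpi|^{\ell-1}=|\ell|$.

We show that the zeros are simple in each of the following cases:
\begin{enumerate}
\item for $D_0^2-4$, if $|E|\le1$ and $E\not\equiv\pm2\pm2\lambda$;
\item for $D_y^2-4$, if $E\equiv\pm2\pm2\lambda$;
\item for $D_0^2-4$, if $1<|E|<|\varpi|^{-1}$;
\item for $D_y^2-4$, if $|E|\ge|\varpi|^{-1}$.
\end{enumerate}
Let $D$ be the trace in question, so that $b=\chi=1$ in cases (1) and (3). Fix $z$ with $D(z)=\pm2$. Some $|w_n|\le1$, since otherwise $|D|=\prod|w_n|>1$.

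\subsection{Cases (1)--(3)}
Put $m_0=\max(1,|E|)$, so that $m_0|\varpi|<1$. In cases (1) and (2) we must have $|z|=1$. In case (3), $\max(|z|,|z|^{-1})=|E|$ and $w_n\equiv W(z)$ for all $n$. In all three cases $|W(\chi^jz)|\le1$ and $|\partial^iW(\chi^jz)|\le m_0$. Also $D\equiv w^\ell$, whence $w\equiv\pm2$.

We have $|\partial w|=m_0$. This is clear in case (3). In the other two, $\partial w\equiv0$ would give $z^b\equiv\pm1$ and $\Delta(E)\equiv\pm2\pm2\lambda^b$. That is excluded by hypothesis in case (1), and by \eqref{units} in case (2).

Let $K$ denote the tridiagonal determinant with the given diagonal and off-diagonal entries $-1$. Then
\[
\partial D=\sum_{n\bmod b\ell}\partial w_n\,K(w_{n+1},\dots,w_{n+b\ell-1}).
\]
Fix $n$ modulo $b$, and let $m\in\{1,\dots,\ell\}$ be its residue modulo $\ell$. Put $r=(\ell-1)/2$ and expand each $\zeta^{\pm(m+j)^2}$ by the binomial series in $\varpi$. The summand becomes
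\[
\sum_{i=0}^r\varpi^iP_i(m)+O(m_0^{r+2}|\varpi|^{r+1}),
\]
where $O$ has constant $1$, and $P_i$ is a polynomial of degree at most $2i$ with coefficients bounded by $m_0^{i+1}$. The coefficient of $m^{2i}$ in $P_i$ is found by replacing every $\zeta^{(m+j)^2}$ with the formal series $\exp(\varpi m^2)$. So it equals $\partial^i/i!$ applied to the summand with $\zeta=1$.

The sum of $m^j$ over $m$ is $0$ modulo $\ell$ for $0\le j<2r$, and is $-1$ for $j=2r$. The summands with $\zeta=1$, summed over $n$ modulo $b$, give $U(w)\partial w$, where
\[
U(\mu+\mu^{-1})=\frac{\mu^\ell-\mu^{-\ell}}{\mu-\mu^{-1}}.
\]
As a polynomial, $U(w)=(w^2-4)^r$ modulo $\ell$. Therefore
\[
\partial D=-\frac{\varpi^r}{r!}\,\partial^r\big[(w^2-4)^r\partial w\big]+O(m_0^{r+2}|\varpi|^{r+1}).
\]
In the Leibniz expansion, the term $r!\,(2w\,\partial w)^r\partial w$ has absolute value $m_0^{r+1}$. Every other term retains a factor $w^2-4\equiv0$ and is smaller. Hence $|\partial D|=m_0^{r+1}|\varpi|^r\ne0$.

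\subsection{Case (4)}
After inverting $z,\chi,\zeta$ if necessary, $|z|=|E|$. Choose $n$ with $|w_n|$ minimal. Let $n'$ be congruent to $n$ modulo $b$ and to $-n$ modulo $\ell$. Then $w_{n'}=w_n$. For any other site $m$, the difference $|w_m-w_n|$ equals $|E|$ if $b\nmid m-n$, and equals $|E\varpi|\ge1$ otherwise. So $|w_m|=|E|$ in the first case and $|w_m|\ge1$ in the second.

The function $D\mp2$ is the determinant of the periodic or antiperiodic matrix with diagonal $(w_m)$. On each arc complementary to $\{n,n'\}$, adjacent entries satisfy $|w_mw_{m+1}|>1$. So the restriction to the arc is invertible, and its inverse satisfies $|G(i,j)|=\prod_{i\le m\le j}|w_m|^{-1}$ for $i\le j$. We take the Schur complement onto $\{n,n'\}$. Its corrections, and their $\partial$-derivatives, are at most $|E|^{-1}$, while $|\partial w_n|=|E|$. If $n=n'$, this already shows that the zero is simple.

Otherwise we must show that $d_nd_{n'}-\tau^2$ has a simple zero, where
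\[
d_n=w_n-G(n+1,n+1)-G(n-1,n-1),\qquad|\tau|\le|E|^{1-b}\le|E|^{-4}.
\]
At the zero, $|w_n|\le|E|^{-1}$. Put $a=\lambda z\chi^n\zeta^{n^2}$ and $v=\chi\zeta^{2n}$. Then
\[
w_{n+j}=a(1-v^j\zeta^{j^2})+w_n+\lambda^2a^{-1}(1-v^{-j}\zeta^{-j^2}).
\]
At $n'$ the same formula holds with $v'=\chi\zeta^{-2n}$. Also
$G(n\pm1,n\pm1)=w_{n\pm1}^{-1}+w_{n\pm1}^{-2}w_{n\pm2}^{-1}+O(|E|^{-5})$. Hence
\[
w_n-d_n=\frac1a\Big(1+\frac{1-\zeta^2}{1+\zeta^2-\zeta(v+v^{-1})}\Big)+R(v)+O(|E|^{-5}).
\]
Here $a^3R$ is a rational function with integral coefficients whose denominator is a unit at $v$ and $v'$. So $|R(v)-R(v')|\le|\varpi||E|^{-3}$. The difference
\[
v+v^{-1}-v'-v'^{-1}=(\chi-\chi^{-1})(\zeta^{2n}-\zeta^{-2n})
\]
has absolute value $|\varpi|$. It follows that $|d_n-d_{n'}|=|\varpi|^2/|E|>|\tau|$.

Since $d_nd_{n'}=\tau^2$, one of $d_n,d_{n'}$ has absolute value $|\varpi|^2/|E|$ and the other is smaller. So exactly one term dominates in $d_n\partial d_{n'}+d_{n'}\partial d_n-2\tau\partial\tau$, and this derivative is nonzero. \qed

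\section{Paths in trees. Proofs of Lemmas \ref{edge} and \ref{growth}}
Passing from hyperbolic space to a tree by rescaling is a device of Bestvina and Paulin \cite{Be,Pa}. We apply it to a holomorphic family.

\subsection{The limit path}
Fix $\ell$ and $E_0$, and let $\Lambda$ refer to them. Let $E_j\to E_0$ and $\alpha_j=2/\ell+\delta_j$ with $\delta_j\downarrow0$. For $p=(\xi,\eta)\in\C^2$ with $\im p=(s,t)$, put $s_p(c)=s+ct$. The functions
\[
\delta_j\log\|A_{[a/\delta_j,\,b/\delta_j)}(\xi,\delta_j\eta)\|
\]
are plurisubharmonic, nonnegative, and at most $C(b-a+\delta_j)(1+\max_{[a,b]}|s_p|)$. Along a subsequence they converge in $L^1_{\rm loc}$, for all $a\le b$, to plurisubharmonic functions $d_{a,b}=d_{b,a}$.

The number $2\log\|A\|$ is the displacement of the base point of hyperbolic $3$-space under $A$. So the triangle inequality and the four-point condition
\[
d_{a,b}+d_{a',b'}\le\max\{d_{a,a'}+d_{b,b'},\ d_{a,b'}+d_{a',b}\}
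\]
hold almost everywhere. Both sides are plurisubharmonic, so they hold everywhere. Thus for each $p$ there is a Lipschitz path $\Gamma_p$ in a real tree with $d_{a,b}(p)=\operatorname{dist}(\Gamma_p(a),\Gamma_p(b))$.

Near site $c/\delta_j$ the product is locally close to the cocycle with parameters $(c,s_p(c))$. By (S1) and (S2),
\begin{equation}\label{speed}
d_{a,b}(p)\le\int_a^b\Lambda(c,s_p(c))\,dc,
\end{equation}
with equality if $(c,s_p(c))$ is hyperbolic for all $c\in[a,b]$.

The function $d_{a,b}$ is $1$-periodic in $\xi$. It is $\ell$-periodic in $\eta$, as one sees by shifting the interval by $\ell$ sites. Let $\bar d_{a,b}(s,t)$ be its mean over the real parts. This mean is convex in $(s,t)$, $2\pi(b-a)$-Lipschitz in $s$, and continuous in all variables. If $[a,b]$ is admissible with height $s$, then
\begin{equation}\label{adm}
\bar d_{a,b}(0,0)\ge\int_a^b(\Lambda(c,s)-2\pi s)\,dc>0.
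\end{equation}

\begin{lemma}\label{nofold}
Let $I$ be an open interval, and let $\Omega\supset\R^2$ be a connected open set invariant under real translations. Suppose that $\Lambda(c,s_p(c))=\Lambda(c,0)>0$ for irrational $c\in I$ and $p\in\Omega$. Suppose also that for each $c_0\in I$ there is a translate of $\R^2$ in $\Omega$ on which $d_{a,b}\not\equiv0$ whenever $a<c_0<b$ are close to $c_0$. Then $d_{a,b}=\int_a^b\Lambda(c,0)\,dc$ on $\Omega$ for all $[a,b]\subset I$.
\end{lemma}
\begin{proof}
The defect $\int_a^b\Lambda(c,0)\,dc-d_{a,b}$ is nonnegative and superharmonic on $\Omega$. So it vanishes everywhere or nowhere. Let $X$ be the set of points of $I$ having no neighborhood with zero defect. It is closed in $I$. It contains no irrational $c$, since $(c,0)$ is then hyperbolic. If $X$ is nonempty, it therefore has an isolated point $c_0$.

A local geodesic in a tree is a geodesic, so $\Gamma_p$ is geodesic on each side of $c_0$. The defect across $c_0$ is twice the length along which the two geodesics overlap. By lower semicontinuity and periodicity, it has a positive lower bound on each translate of $\R^2$. Choose $a<c_0<b$ close to $c_0$ so that the two arcs have the same length. Then $d_{a,b}=0$ on that translate, a contradiction. So $X$ is empty.
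\end{proof}

\subsection*{Proof of Lemma \ref{edge}}
For $|E|>2+2\lambda$ every $(c,0)$ is hyperbolic. By symmetry it suffices to take $\ell_j\to\infty$, $E_j\to E_0=2+2\lambda$ and $y_j\to y$, and to show that $y_j$ is admissible along a subsequence.

Form the limit path with $\ell=1$ and $\delta_j=2/\ell_j$, using $y_j$ in place of $\delta_j\eta$. The construction and Lemma \ref{nofold} apply in the single variable $\xi$, with the frequency $c$ shifted by $y$.

Since $E_0-\phi\ge2$, the cone $\{u(n)\ge u(n-1)\ge0\}$ is invariant. This gives $\Lambda_1(c,0)\ge\gamma_0:=\int\log(E_0-1-\phi)>0$ for all $c$. By \eqref{AMO}, the first hypothesis of Lemma \ref{nofold} holds on the strip $|s|<s_*+\gamma_0/2\pi$. By \eqref{Her}, the second holds on any line $s>s_*$ in that strip. So $d_{a,b}$ is constant on the strip, and $d_{0,T}=T\gamma_1$ for integers $T\ge1$, where $\gamma_1=\int_0^1\Lambda_1(c,0)\,dc$.

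Let $n=\ell_j$. By Hartogs' lemma, $u_n(\cdot,y_j)$ and $u_{2n}(\cdot,y_j)$ are at most $\gamma_1+o(1)$ for $|s|\le s_*$. They converge to $\gamma_1$ in $L^1$. By Cartan's estimate there is a line at height $s_j\to0$ on which $u_{2n}\ge1.9\gamma_1$. On this line Lemma \ref{AP} applies to any number of consecutive blocks $A_n$, and gives uniform growth at rate at least $\gamma_1/2$. Hence $(y_j,s_j)$ is hyperbolic and $y_j$ is admissible. \qed

\subsection{The path does not return through an anchor}
\begin{lemma}\label{cut}
If $c_0$ is an anchor and $b_-<c_0<b_+$, then $\bar d_{b_-,b_+}=\bar d_{b_-,c_0}+\bar d_{c_0,b_+}$ at $(0,0)$.
\end{lemma}
\begin{proof}
\emph{Step 1: a smooth curve of corners.} Take an irrational point close to $c_0$ with a corner close to $0$. Enclose the corner between two nearby hyperbolic heights. They remain hyperbolic on a small interval of $c$. In this interval choose an irrational $c_1$ for which the number of slopes between the two heights is maximal. Let $\kappa_1<\kappa_2$ be consecutive slopes, attained at hyperbolic heights $s_1<s_2$.

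All the slopes persist near $c_1$, and by maximality no new one appears. So for irrational $c$ near $c_1$ and $s$ near $[s_1,s_2]$,
\[
\Lambda(c,s)=\max_{i=1,2}\{\Lambda(c,s_i)+\kappa_i(s-s_i)\}.
\]
The corner lies on a smooth curve $s=\sigma(c)$.

Choose a small $t_0\ne\sigma'(c_1)$ and put $s_0=\sigma(c_1)-c_1t_0$. Take a short interval $[a_-,a_+]$ around $c_1$, and consider only $p$ with $\im p$ close to $(s_0,t_0)$. The graph of $s_p$ crosses $\sigma$ at a single point $c_*=c_*(s,t)$ of $(a_-,a_+)$. Put $\tau=t-\sigma'(c_*)\ne0$, and let $\Lambda_*>0$ be the value of the above maximum at the crossing.

\emph{Step 2: $\Gamma_p$ is geodesic on $[a_-,a_+]$.} Let $[a,b]$ lie on one side of $c_*$. Move $s$ so that the graph moves away from $\sigma$, until it is near the hyperbolic height $s_1$ or $s_2$. Meanwhile the right side of \eqref{speed} is affine in $s$, and at the end equality holds. By the maximum principle in $\xi$, equality held at the start.

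So the path is geodesic on each side of $c_*$, with speed tending to $\Lambda_*$. Where the two geodesics overlap, $d_{c_*-\epsilon,c_*+\epsilon}=o(\epsilon)$. This function is always at most $2\epsilon\Lambda_*+O(\epsilon^2)$. Its mean is $2\epsilon\Lambda_*+O(\epsilon^2)$, because changing $s$ by $O(\epsilon)$ moves the crossing out of the interval. So overlap occurs only on a null set, and equality holds in \eqref{speed} on $[a_-,a_+]$.

\emph{Step 3: second derivatives.} For plurisubharmonic $v$ and real $b$, let $Q_v(b)$ be the absolutely continuous density of the Laplacian of $v$ along the complex lines of direction $(-b,1)$. This direction keeps $s_p(b)$ fixed. For almost every $p$, $Q_v$ is a nonnegative polynomial in $b$ of degree at most two. For a smooth function $F(s,t)$ the same definition gives $Q_F(b)=(\partial_t-b\partial_s)^2F$. By Lemma \ref{APR}, applied on lines, a linear relation among such functions on a measurable set implies the same relation among their polynomials almost everywhere on that set.

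Let $F_-$ and $F_+$ be the lengths of the path over $[a_-,c_*]$ and $[c_*,a_+]$. They are smooth in $(s,t)$. Along $\partial_t-b\partial_s$,
\[
\dot c_*=\frac{b-c_*}\tau,\qquad\ddot c_*=-\frac{2(b-c_*)}{\tau^2}+\frac{\sigma''(c_*)(b-c_*)^2}{\tau^3}.
\]
Differentiating the integrals that define $F_\pm$ gives, for some real $K=K(s,t)$,
\begin{equation}\label{PQ}
Q_{F_++F_-}=\frac{\kappa_2-\kappa_1}{|\tau|}(b-c_*)^2,\qquad
P:=Q_{F_+-F_-}=\frac{4\Lambda_*}{\tau^2}(b-c_*)+K(b-c_*)^2 .
\end{equation}

Give a time $b'$ the sign $-$, $0$ or $+$ according as the projection of $\Gamma_p(b')$ to the segment $\Gamma_p([a_-,a_+])$ lies before, at, or after $\Gamma_p(c_*)$. If $b',b''$ have signs $+,-$, then for rationals $a'<c_*<a''$ close to $c_*$,
\[
d_{b',b''}=d_{b',a''}+d_{a',b''}+(F_++F_-)+\text{an affine function of }(s,t).
\]
For the signs $+,0$ the same identity holds with $F_+-F_-$. For the signs $0,-$ it holds with $F_--F_+$. There are countably many choices of $a',a''$. So for fixed $b',b''$ and almost every $p$,
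\begin{equation}\label{signs}
Q_{d_{b',b''}}\ge\begin{cases}Q_{F_++F_-}&\text{for the signs }+,-,\\ P&\text{for the signs }+,0,\\ -P&\text{for the signs }0,-.\end{cases}
\end{equation}

\emph{Step 4: short pieces.} Divide each of $[b_-,a_-]$ and $[a_+,b_+]$ into $m$ equal pieces $[b_i,b_{i+1}]$, and write $Q_i=Q_{d_{b_i,b_{i+1}}}$. On a fixed ball $0\le d_{b_i,b_{i+1}}\le C/m$. So the coefficients of $Q_i$ have $L^1$ norm $O(1/m)$. In the direction $(-b_i,1)$ the bound $C/m$ holds on discs of radius $m$. Jensen's formula then gives $\int Q_i(b_i)\,dp\le C/(m\log m)$.

Sum over $i$ and use Fatou's lemma. For almost every $p$ there is a sequence $m\to\infty$ along which all $Q_i$ are uniformly bounded and $\max_iQ_i(b_i)\to0$. A nonnegative quadratic polynomial with a zero is a multiple of a square. So every limit of polynomials $Q_i$ with $b_i\to b^*$ has the form $\mu(b-b^*)^2$ with $\mu\ge0$.

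\emph{Step 5: conclusion.} Fix such a $p$, for which \eqref{signs} also holds for all the pieces. For large $m$ in the sequence, no piece has the signs $+,-$ at its ends. Otherwise \eqref{signs} would fail in the limit at $b=b^*\ne c_*$.

The time $a_+$ has sign $+$. Suppose $b_+$ does not. The first change of sign is from $+$ to $0$. In the limit, $P\le\mu(b-b^*)^2$ with $b^*>c_*$. The roots of $P$ are simple, so $P(b^*)<0$. By \eqref{PQ} this forces $K<0$, and $P<0$ on $[b^*,\infty)$. If $b_+$ had sign $-$, a later piece would have the signs $0,-$. In the limit this gives a point of $[b^*,\infty)$ where $P\ge0$, which is impossible.

So $b_+$ has sign $+$, or it has sign $0$ and $K<0$. In the same way $b_-$ has sign $-$, or it has sign $0$ and $K>0$. In particular the two signs are not both $0$. Hence the geodesic from $\Gamma_p(b_-)$ to $\Gamma_p(b_+)$ passes through $\Gamma_p(c_*)$.

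Averaging gives $\bar d_{b_-,b_+}=\bar d_{b_-,c_*}+\bar d_{c_*,b_+}$ for almost every $(s,t)$ near $(s_0,t_0)$. The point $(c_1,s_0,t_0)$ can be taken arbitrarily close to $(c_0,0,0)$, and the lemma follows by continuity.
\end{proof}

\subsection*{Proof of Lemma \ref{growth}}
We claim that $\bar d_{0,T'}(0,0)\ge2\gamma T'$ for large $T'$, with constants independent of the limit path.

In case (a), take anchors $c_0<c_1<c_0+1$ with $[c_0,c_1]$ admissible. (If the two given anchors are farther apart, we are in case (b).) Their integer translates have the same properties. Cut at all of them by Lemma \ref{cut}, and apply \eqref{adm} once in each period.

In case (b), if there are infinitely many anchors modulo $1$, two of them lie in a short admissible interval and the preceding argument applies. Otherwise, near each point that is not an anchor, Lemma \ref{nofold} applies with a thin $\Omega$. Its second hypothesis is \eqref{adm}. So the path is geodesic between consecutive anchors for real $p$. Lemma \ref{cut} then gives $\bar d_{0,T'}(0,0)=\int_0^{T'}\Lambda(c,0)\,dc$, which proves the claim.

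By \eqref{PL}, $\liminf\max u_N\ge2\gamma$ for $N=\lceil T'/\delta\rceil$ as $(\delta,E)\to(0,E_0)$. Finally, $\max u_N\le\max u_n+Cn/N$, so it suffices to take $T'$ much larger than $T$. \qed

\section{From one scale to all scales. Proof of Lemma \ref{crit}}
The induction follows the scheme of \cite{GS,BGS}. We have no initial large deviation estimate, so we derive one from a uniform upper bound.

\begin{lemma}\label{upper}
Let $K$ be large, $n\ge n_0$, $N\ge K^{20}n$ and $\omega(N)\le K$. Then $\max u_N\le L_n+C/K$.
\end{lemma}
\begin{proof}
Smooth $u_n$ with radial kernels over complex discs of radii $1/K$ in $x$ and $1/(Kn)$ in $y$. The result dominates $u_n$. Its mean over $\T^2$ is at most $L_n+C/K$, by convexity of the means of $u_n$ in the imaginary parts. Taking Fej\'er means, we get a bounded trigonometric polynomial $v\ge u_n$ with mean at most $L_n+C/K$ and frequencies $|k|\le K^3$, $|l|\le K^3n$. By subadditivity,
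\[
u_N\le\frac1N\sum_{j<N}v\circ f^j+\frac{Cn}N.
\]
The points $l\alpha$, $0\le l\le K^3n$, are $1/(K^4n)$-separated. By Cauchy--Schwarz, the terms with $k=0\ne l$ contribute at most $CK^4n/N$.

For $k\ne0$, choose a reduced $p/q$ with $q\le N/K^3$ and $|k\alpha/2-p/q|\le K^3/(qN)$. By \eqref{DC}, $q\ge N/(2K^7)$. Lemma \ref{FJK} bounds each corresponding exponential sum by $CK^{7/2}\sqrt N$. Also $\sum_l|\hat v(k,l)|\le C(K^3n)^{1/2}$. So these terms contribute at most $CK^8\sqrt{n/N}\le C/K$.
\end{proof}

\begin{lemma}\label{dev}
Let $N\ge n_0$ and $\max u_N-L_N\le\epsilon$, and suppose $r=(\epsilon\,\omega(N))^{1/6}\le1$. Then $\mes\{u_N<L_N-\kappa\}\le Ce^{-\kappa/(Cr)}$ for all $\kappa>0$.
\end{lemma}
\begin{proof}
Put $g=\max u_N-u_N\ge0$. Let $m$ be its mean over a strip $\T\times[y_0,y_0+1/N]$. Since $|g\circ f-g|\le C/N$, its mean is at least $m/2$ on the images of the strip under $f^j$, $0\le j\le mN/C$. By \eqref{DC} these images overlap at most $\omega(N)+1$ times. Hence $m^2\le C\epsilon\,\omega(N)$, that is, $m\le Cr^3$.

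So every square of side $r$ in the coordinates $(x,Ny)$ contains a point where $g\le Cr$. By \eqref{PL}, $g\ge-Cr$ within complex distance $10r$ of that point. Apply Cartan's estimate to $-g$ on each real line through the point, and integrate in polar coordinates.
\end{proof}

\subsection*{Proof of Lemma \ref{crit}}
Let $K$ be a large even integer depending on $\gamma$. The sequence $L_{n_0K^{100j}}$ is decreasing and bounded. For some $j\le CK^2$ it drops by at most $K^{-2}$ at the next step. Put
\[
N_0=n_0K^{100j},\qquad K_i=K^{2^i},\qquad N_{i+1}=K_i^{20}N_i,\qquad R=K^{100(CK^2+1)}.
\]
Then $N_1\le Rn_0$, $N_{i+2}\le K_i^{80}N_0$, and $\omega(N_{i+2})\le K_i^{1/2}$. We prove
\begin{equation}\label{ind}
L_{N_i}-L_{2N_{i+1}}\le1/K_i.
\end{equation}
For $i=0,1$ this holds by the choice of $j$. Assume it for all indices up to $i+1$, and put $N=N_{i+1}$.

Lemma \ref{upper} gives $\gamma\le\max u_{N_1}\le L_{N_0}+C/K$. Hence $L_{2N}\ge\gamma-C/K\ge\gamma/2$. It also gives $\max u_n-L_n\le C/K_i$ for $n=N,2N$. By Lemma \ref{dev}, both $u_N$ and $u_{2N}$ are within $\gamma/100$ of $L_N$ outside a set of measure $C\exp(-K_i^{1/12}/C)$.

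Apply Lemma \ref{AP} to $m$ consecutive blocks of length $N$, and integrate. For $K_{i+1}^{20}\le m\le2K_{i+1}^{60}$ this yields
\[
|L_{mN}-(2L_{2N}-L_N)|\le CK_{i+1}^{-20}.
\]
Comparing the two extreme values of $m$ gives \eqref{ind} for the index $i+2$.

It follows that $L\ge\gamma/2$ and $L_{N_i}-L\le2/K_i$. For $N_{i+1}\le N<N_{i+2}$, Lemma \ref{upper} gives $\max u_N\le L+C/K_i$, and $K_i\ge(N/N_0)^{1/80}$. Together with Lemma \ref{dev} this proves \eqref{LDT}. \qed

\section*{Appendix A. Proof of Theorem \ref{loc}}
Given \eqref{LDT}, the argument is that of \cite{BG,BGS}. It uses \cite[Lemma 15.26]{B3}:

\emph{Let $\mathcal S\subset\T^3$ be semi-algebraic of degree $B$ and of measure less than $e^{-B^\sigma}$, $\sigma>0$. If $\log\log M\ll\log B\ll\log M$, then for each fixed $\theta$ the set of $\alpha$ with $(\alpha,f^j\theta)\in\mathcal S$ for some $j\sim M$ has measure less than $M^{-c}$, for some $c>0$.}

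By reflection the same holds for negative $j$.

Fix $\theta$ and $a_3$, so that \eqref{LDT} is uniform in $\alpha\in\mathcal A$ and $|E|\le4$. Call a phase \emph{$(n,E)$-good} if, on one of the intervals $[0,n)$, $[1,n)$, $[0,n-1)$, $[1,n-1)$, the Green's function satisfies
\[
|G_E(i,j)|\le e^{-\gamma|i-j|+\gamma n/10}.
\]
By \eqref{LDT} and Cramer's rule, the other phases have measure at most $e^{-n^\beta}$. The bound survives, up to a constant factor, perturbations of size $e^{-Cn}$ in the potential or the energy. After replacing the cosine by a Taylor polynomial, we may therefore treat the condition as semi-algebraic of degree $n^C$ in the frequency, phase and energy.

Let $\psi\ne0$ be a polynomially bounded solution of $H_\theta\psi=E\psi$, where $|E|\le4$. The $(n^2,E)$-good set has degree $n^C$ and measure above $\frac12$. So it contains a square of side $n^{-C}$. By the polynomial discrepancy bound \cite[Lemma 3.7]{HJ}, there are good boxes of length $n^2$ on both sides of the origin, within distance $n^{C_1}$. Near their centers $|\psi|\le e^{-\gamma n^2/4}$. Truncating $\psi$ there shows that, for large $n$, $E$ is within $Ce^{-\gamma n^2/4}$ of the set $\mathcal E_n(\alpha)$ of eigenvalues of restrictions of $H_\theta$ to subintervals of $[-n^{C_1},n^{C_1}]$.

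Consider the pairs $(\alpha,\theta')$ such that $\theta'$ is not $(n,E')$-good for some $E'\in\mathcal E_n(\alpha)$. Keep only those $\alpha$ whose fiber contains no square of side $e^{-n^\beta/4}$, and call the resulting set $\mathcal S$. It is semi-algebraic of degree $n^C$ and has measure at most $n^Ce^{-n^\beta/4}$. No $\alpha\in\mathcal A$ with the given $a_3$ has been discarded, since $\mathcal E_n(\alpha)$ has at most $n^C$ elements.

Apply the quoted lemma with dyadic $M$ and $n=\lfloor M^\epsilon\rfloor$, where $\epsilon$ is small. By Borel--Cantelli, the following holds for almost every such $\alpha$ and every $\psi$. For large $M$, all boxes of length $n$ centered in $M/2\le|j|\le4M$ are good at energy $E$. For these $j$,
\[
|\psi(j)|\le e^{-\gamma n/3}\max_{|i-j|\le n}|\psi(i)|.
\]
Iterating gives $|\psi(j)|\le e^{-\gamma M/10}$ for $M\le|j|\le2M$. So every polynomially bounded solution decays exponentially, and Shnol's theorem completes the proof. \qed

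\begin{thebibliography}{HLS2}
\bibitem[APR]{APR} L. Ambrosio, A. Ponce, R. Rodiac, \emph{Critical weak-$L^p$ differentiability of singular integrals}, Rev. Mat. Iberoam. 36 (2020).
\bibitem[Av]{Av} A. Avila, \emph{Global theory of one-frequency Schr\"odinger operators}, Acta Math. 215 (2015).
\bibitem[Be]{Be} M. Bestvina, \emph{Degenerations of the hyperbolic space}, Duke Math. J. 56 (1988).
\bibitem[B1]{B1} J. Bourgain, \emph{Positive Lyapounov exponents for most energies}, Lecture Notes in Math. 1745, Springer, 2000.
\bibitem[B2]{B2} J. Bourgain, \emph{On the spectrum of lattice Schr\"odinger operators with deterministic potential}, J. Anal. Math. 87 (2002).
\bibitem[B3]{B3} J. Bourgain, \emph{Green's function estimates for lattice Schr\"odinger operators and applications}, Princeton Univ. Press, 2005.
\bibitem[BG]{BG} J. Bourgain, M. Goldstein, \emph{On nonperturbative localization with quasi-periodic potential}, Ann. of Math. 152 (2000).
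\bibitem[BGS]{BGS} J. Bourgain, M. Goldstein, W. Schlag, \emph{Anderson localization for Schr\"odinger operators on $\Z$ with potentials given by the skew-shift}, Comm. Math. Phys. 220 (2001).
\bibitem[DK]{DK} P. Duarte, S. Klein, \emph{Lyapunov exponents of linear cocycles}, Atlantis Press, 2016.
\bibitem[FK]{FK} A. Fedotov, F. Klopp, \emph{On the singular spectrum for adiabatic quasi-periodic Schr\"odinger operators on the real line}, Ann. Henri Poincar\'e 5 (2004).
\bibitem[FJK]{FJK} H. Fiedler, W. Jurkat, O. K\"orner, \emph{Asymptotic expansions of finite theta series}, Acta Arith. 32 (1977).
\bibitem[Fu]{Fu} A. Furman, \emph{On the multiplicative ergodic theorem for uniquely ergodic systems}, Ann. Inst. H. Poincar\'e Probab. Statist. 33 (1997).
\bibitem[GS]{GS} M. Goldstein, W. Schlag, \emph{H\"older continuity of the integrated density of states for quasi-periodic Schr\"odinger equations and averages of shifts of subharmonic functions}, Ann. of Math. 154 (2001).
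\bibitem[GF]{GF} M. Griniasty, S. Fishman, \emph{Localization by pseudorandom potentials in one dimension}, Phys. Rev. Lett. 60 (1988).
\bibitem[HJ]{HJ} R. Han, S. Jitomirskaya, \emph{Quantum dynamical bounds for ergodic potentials with underlying dynamics of zero topological entropy}, Anal. PDE 12 (2019); numbering as in arXiv:1607.08576.
\bibitem[HLS1]{HLS1} R. Han, M. Lemm, W. Schlag, \emph{Effective multi-scale approach to the Schr\"odinger cocycle over a skew-shift base}, Ergodic Theory Dynam. Systems 40 (2020).
\bibitem[HLS2]{HLS2} R. Han, M. Lemm, W. Schlag, \emph{Weyl sums and the Lyapunov exponent for the skew-shift Schr\"odinger cocycle}, J. Spectr. Theory 10 (2020).
\bibitem[He]{He} M. Herman, \emph{Une m\'ethode pour minorer les exposants de Lyapounov et quelques exemples montrant le caract\`ere local d'un th\'eor\`eme d'Arnold et de Moser sur le tore de dimension 2}, Comment. Math. Helv. 58 (1983).
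\bibitem[JSY]{JSY} W. Jian, Y. Shi, D. Yan, \emph{All coupling localization for quadratic skew-shift Schr\"odinger operators}, arXiv:2612.36474.
\bibitem[Kr]{Kr} H. Kr\"uger, \emph{An explicit skew-shift Schr\"odinger operator with positive Lyapunov exponent at small coupling}, arXiv:1206.1362.
\bibitem[Pa]{Pa} F. Paulin, \emph{Topologie de Gromov \'equivariante, structures hyperboliques et arbres r\'eels}, Invent. Math. 94 (1988).
\bibitem[SW]{SW} Y. Shi, L. Wen, \emph{All coupling Anderson localization in the quantum kicked rotor model}, arXiv:2611.18320.
\end{thebibliography}
\end{document}
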